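# The curious hard Lefschetz theorem for log symplectic pairs of arbitrary weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harder proved the curious hard Lefschetz property for log symplectic pairs which have simple normal crossings and pure weight 2. We prove a curious hard Lefschetz theorem for every log canonical log symplectic pair with smooth interior, with no condition on the weight. We determine exactly which mixed Hodge numbers of such pairs can be nonzero. We also show that a simply connected interior is, up to codimension two, a product of three of pure weights 0, 1 and 2.

## 1. Introduction

The purpose of this paper is to find the Lefschetz theorem satisfied by the cohomology of an arbitrary log symplectic pair. We use that term in the following sense.

**Definition 1.1.** Let $X$ be a normal projective variety of dimension $n=2d$ and $Y$ a reduced divisor. Assume that $(X,Y)$ is log canonical and that its *interior* $U=X\setminus Y$ is smooth. The pair is *log symplectic* if there is a reflexive logarithmic 2-form $\sigma$ such that $\sigma^d$ trivializes $\mathscr O_X(K_X+Y)$. Its *coregularity* $c$ is the least dimension of a stratum of a dlt modification, with $c=n$ if $Y=\emptyset$.

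This includes the snc log symplectic pairs of [Ha]. Some bound on the singularities is needed for $\sigma$ to be visible in cohomology: three concurrent lines in $\mathbb P^2$ form an anticanonical divisor whose complement has $H^2=0$.

Write $I^{p,q}$ for Deligne's splitting of $H^*(U;\mathbb C)$. The form $\sigma$ has *pure weight $w$* if its class lies in $I^{2,w}$. The variety $U$ has the *curious hard Lefschetz property* if its cohomology is Hodge–Tate and some $\alpha\in \mathrm{Gr}^W_4H^2(U;\mathbb Q)$ induces isomorphisms
$$\alpha^k:\mathrm{Gr}^W_{2d-2k}H^\ell(U;\mathbb Q)\longrightarrow \mathrm{Gr}^W_{2d+2k}H^{\ell+2k}(U;\mathbb Q)\qquad(k,\ell\ge0).$$
Hausel and Rodriguez-Villegas [HRV] discovered this property for character varieties. Mellit [Me] proved it in all ranks, and Lam and Speyer [LS] proved it for many cluster varieties. Harder [Ha, Theorem 1.7] proved it for all snc log symplectic pairs of pure weight 2.

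Harder's proof needs $\sigma$ to be homogeneous for the Deligne splitting. This fails in general, even for pairs which are not products (Example 4.3). Our main theorem removes both of his hypotheses. Put $A=\mathrm{Gr}^WH^*(U;\mathbb Q)$.

**Theorem 1.2** (Section 3.3). *Let $(X,Y)$ be any log symplectic pair. Let $\alpha$ be a Zariski general element of $\mathrm{Gr}^W_4H^2(U;\mathbb Q)$, and let $r$ be the largest integer with $\alpha^r\ne0$. Then $A$ has a ring grading $A=\bigoplus_{j=0}^{2r}A_{(j)}$ by graded Hodge substructures, with $\alpha\in A_{(2)}$, such that*
$$\alpha^k:A_{(r-k)}\longrightarrow A_{(r+k)}$$
*is an isomorphism for all $k\geq 0$. One has $d-c\le r\le d-c/2$. If $c=0$, then $A_{(j)}=\mathrm{Gr}^W_{2j}H^*(U;\mathbb Q)$.*

The point is that the grading is multiplicative. It need not exist for special $\alpha$ (Example 4.2). The case $c=0$ contains Harder's theorem.

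**Corollary 1.3** (Section 3.3). *For a log symplectic pair, the following are equivalent: $c=0$; $\sigma$ has pure weight 2; $H^*(U)$ is Hodge–Tate; $U$ has the curious hard Lefschetz property.*

Theorem 1.2 is one part of a larger symmetry.

**Theorem 1.4** (Sections 3.2, 3.3). *Every log symplectic pair has a log symplectic form $\sigma_0+\sigma_1+\sigma_2$ in which $\sigma_w\in I^{2,w}$ has constant rank $2d_w$, the class of $\sigma_2$ in $\mathrm{Gr}^W_4$ is rational, and*
$$d_0+d_1+d_2=d,\qquad 2d_0+d_1=c,\qquad d_2=r.$$
*The classes $\sigma_0,\bar\sigma_0,\sigma_1,\bar\sigma_1,\sigma_2$ and their dual Lefschetz operators generate an action of $(\mathfrak{sl}_2\times\mathfrak{sl}_2)\times\mathfrak{sl}_3\times\mathfrak{sl}_2$ on $A_{\mathbb C}$, where the factor of weight $w$ is omitted if $d_w=0$.*

In pure weight 2, Harder showed that $H^\ell(U)$ is Hodge–Tate and vanishes for $\ell>n$. Here is the optimal form of these statements.

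**Theorem 1.5** (Section 3.2, Example 4.1). *Fix an even $n$ and $0\le c\le n$. There is a log symplectic pair of dimension $n$ and coregularity $c$ with $I^{p,q}(H^\ell(U))\ne0$ if and only if*
$$\max(p,q)\le \ell\le p+q\le \ell+n-c,\qquad |p-q|\le c,\qquad \ell+|p-q|\le n+c .$$

Finally, the decomposition by weights comes from algebraic geometry.

**Theorem 1.6** (Section 5).

1. *The general leaves of the foliation $\ker(\sigma_0+\sigma_1)$ are algebraic and isomorphic to one another. They are interiors of log symplectic pairs of pure weight 2 and dimension $2r$.*
2. *If $U$ is simply connected, then it is an open subset of a product $U_0\times U_1\times U_2$, with complement of codimension at least two. Here $U_w$ is the interior of a log symplectic pair of pure weight $w$ and dimension $2d_w$, possibly a point.*

The complement in (2) can be nonempty (Example 4.3), so the cohomological results do not follow from the Künneth formula.

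*Remark 1.7.* Generating a Lie algebra by Lefschetz operators and their duals is the method of Verbitsky [Ve] and Looijenga–Lunts [LL] for compact manifolds. Here we have no Hodge–Riemann relations, and we pass to a Levi factor instead. The splitting cannot be taken from a general polystability theorem, since Guenancia [Gu, Theorem D] found log Calabi–Yau pairs with simply connected interior whose logarithmic tangent bundle is not polystable. A close antecedent of Theorem 1.6 is the splitting theorem of Druel, Pereira, Pym and Touzet [DPPT] for Poisson manifolds with a compact symplectic leaf. We do not treat singular interiors or integer coefficients.

**Organization.** Section 2 contains the algebra, and Section 3 applies it to log symplectic pairs. Section 4 gives examples. Section 5 proves Theorem 1.6 and is not used elsewhere. Appendix A reduces log canonical pairs to orbifold normal crossings pairs.

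**Conventions.** Varieties are complex and irreducible. A *triple* $(e,k,f)$ satisfies $[e,f]=k$, $[k,e]=2e$ and $[k,f]=-2f$. It may be zero.

## 2. Symplectic Hodge rings of order two

### 2.1. Definitions

In this section $A=\bigoplus_{\ell\ge0}A^\ell$ is any finite dimensional graded-commutative $\mathbb Q$-algebra with $A^0=\mathbb Q$. Each $A^\ell$ is a direct sum of polarizable pure Hodge structures, and the product is a morphism of Hodge structures. We write $A_{\mathbb C}=\bigoplus A^{p,q;\ell}$ and assume
$$A^{p,q;\ell}\neq0\ \Longrightarrow\ \max(p,q)\le\ell\le p+q.\tag{2.1}$$

An endomorphism has *type* $(p,q;\ell)$ if it shifts the three indices by these amounts. We identify elements of $A$ with multiplication operators. An endomorphism has *order $\le k$* if all its $(k+1)$-fold graded commutators with elements of $A$ vanish. Let $h$ act on $A^{p,q;\ell}$ by $p-d$.

**Definition 2.1.** We call $A$ a *symplectic Hodge ring of order two* if there is a triple $(\sigma,h,\Lambda)$ with $\sigma\in A^2_{\mathbb C}$ and with $\Lambda$ of degree $-2$ and order $\le2$.

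The essential addition to Harder's notion of a symplectic Hodge ring is the condition on the order. We assume it for the rest of the section.

We use four facts about finite dimensional Lie algebras in characteristic zero.

* **(L1)** The intersection of the radical with the derived algebra acts nilpotently in every finite dimensional representation [Bou, I, §5.3].
* **(L2)** A connected reductive group of automorphisms stabilizes a Levi subalgebra [Mo].
* **(L3)** If $[k,e]=2e$ and $k$ is in the image of $\operatorname{ad}e$, then $(e,k)$ extends to a triple. Every nilpotent element of a semisimple Lie algebra extends to a triple [Bou, VIII, §11.2]. If the algebra is graded and $e$ is homogeneous, taking homogeneous components and applying the first statement gives a homogeneous triple.
* **(L4)** If $(e,k,f)$ and $(e,k',f')$ are triples of endomorphisms and $[k,k']=0$, then they are equal. Indeed, $z=k-k'$ is diagonalizable with integer eigenvalues and commutes with $e$, so $\operatorname{tr}z^2=\operatorname{tr}(z[e,f-f'])=0$. Hence $k=k'$, and $(e,k)$ determines $f$.

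### 2.2. A key lemma

For $k\ge0$, let $\mathfrak G_{2-2k}$ consist of the endomorphisms of $A$ of degree $2-2k$ and order $\le k$. The commutator of operators of orders $k$ and $k'$ has order $\le k+k'-1$. So $\mathfrak G=\bigoplus\mathfrak G_j$ is a graded Lie algebra over $\mathbb Q$. We have $\mathfrak G_2=A^2$, and each element of $\mathfrak G_0$ is a derivation plus a scalar. Let $\mathfrak r$ be the radical of $\mathfrak G$.

**Lemma 2.2.** *There is a Levi subalgebra $\mathfrak l=\mathfrak l_{-2}\oplus\mathfrak l_0\oplus\mathfrak l_2$ of $\mathfrak G$ which is a graded Hodge substructure. The triple $(\sigma,h,\Lambda)$ may be chosen in $\mathfrak l_{\mathbb C}$.*

*Proof.* The Mumford–Tate group of $A$ is reductive and acts by graded ring automorphisms. Apply (L2) to its product with the $\mathbb G_m$ defining the degree to obtain $\mathfrak l$. The Killing form pairs $\mathfrak l_j$ perfectly with $\mathfrak l_{-j}$, so $\mathfrak l_j=0$ for $|j|>2$.

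Project $(\sigma,h,\Lambda)$ along $\mathfrak r_{\mathbb C}$ to a triple $(\sigma',h',\Lambda')$ in $\mathfrak l_{\mathbb C}$. Since $h$ normalizes $\mathfrak l_{\mathbb C}$, the element $h-h'\in\mathfrak r_{\mathbb C}$ centralizes it. Thus $h-h'$ is a difference of commuting semisimple operators. It is nilpotent by (L1), so $h'=h$. ∎

### 2.3. Separating the weights

A *triple of weight $w$* is a triple $(e,k,f)$ in $\mathfrak l_{\mathbb C}$ with $e$ of type $(2,w;2)$ and $f$ of type $(-2,-w;-2)$.

**Theorem 2.3.** *There are mutually commuting triples $\mathfrak s_w=(e_w,h_w,f_w)$ of weights $w=0,1,2$ with the following properties.*

1. *$\mathfrak s_2$ is rational, and every element of $A^{2,2;2}$ commuting with $\mathfrak s_2$ lies in $\mathfrak r_{\mathbb C}$.*
2. *$h=h_0+h_1+h_2$.*
3. *$h_w=\delta_w-d_w$, where $d_w$ is the largest integer with $e_w^{d_w}\ne0$ and $\delta_w$ is a derivation with eigenvalues in $\{0,\dots,2d_w\}$. Moreover $d_0+d_1+d_2=d$.*
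4. *The $\mathfrak s_w$ and their conjugates generate the Lie algebra of Theorem 1.4.*

*Proof.* The centralizer of a semisimple subalgebra of $\mathfrak l$ is reductive, and its centre consists of semisimple elements. If it is graded, then by (L3) each of its homogeneous elements of degree 2 extends to a homogeneous triple inside it. The same holds over $\mathbb C$. Also, a sum of commuting triples is a triple, and the bounded nonnegative integer $\operatorname{tr}k^2$ is additive under such sums.

Choose a rational triple $\mathfrak s_2$ of weight 2 with $\operatorname{tr}h_2^2$ maximal. The part of $\mathfrak l_2$ of Hodge weight 4 has type $(2,2;2)$ by (2.1). By duality the part of $\mathfrak l_{-2}$ of Hodge weight $-4$ has the opposite type. Both are defined over $\mathbb Q$. By maximality, no nonzero element of $\mathfrak l_{\mathbb C}$ of type $(2,2;2)$ commutes with $\mathfrak s_2$. Projection to $\mathfrak l_{\mathbb C}$ gives (1).

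Next choose $\mathfrak s_1$ commuting with $\mathfrak s_2$, and then $\mathfrak s_0$ commuting with both, each maximal in the same sense. Let $\mathfrak g_j$ be the $j$-eigenspace of $\operatorname{ad}h$ on $\mathfrak l_j\otimes\mathbb C$. The only types in $\mathfrak g_2$ are $(2,w;2)$ with $w=0,1,2$. So no nonzero element of $\mathfrak g_2$ commutes with all three triples.

(2) Let $(e,k,f)$ be the sum of the three triples. Every $\operatorname{ad}e_w$ kills $\mathfrak g_2$, so $\mathfrak g_2$ is spanned by highest weight vectors, none of them invariant. Hence $\operatorname{ad}k$ is invertible on $\mathfrak g_2$. For $x\in\mathfrak G_2\otimes\mathbb C$ we have
$$[[x,f],e]=[k,x].\tag{2.2}$$
Therefore $[\mathfrak g_0,e]=\mathfrak g_2$. Likewise $[\mathfrak g_0,\sigma]=\mathfrak g_2$. So $e$ and $\sigma$ both have open orbits in $\mathfrak g_2$ under the algebraic group of graded automorphisms of $\mathfrak l_{\mathbb C}$ fixing $h$. The two orbits coincide, so $(e,h)$ extends to a triple. Now (L4) gives $k=h$.

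(3) Since $f_w(1)=0$, the unit is a lowest weight vector, of weight $-d_w$. Thus $h_w+d_w$ is a derivation. The operator $e_w^{d_w+1}$ vanishes, so the eigenvalues of $h_w$ lie in $[-d_w,d_w]$. Evaluating (2) on the unit gives $\sum d_w=d$.

(4) The real triple $\mathfrak s_2$ commutes with $\bar{\mathfrak s}_0$ and $\bar{\mathfrak s}_1$. Consider the triple $(\bar e,\bar h,\bar f)$, where $\bar h=q-d$. Both $e_0$ and $f_0$ have weight zero for $\operatorname{ad}\bar h$. Also $[\bar e,e_0]=[\bar f,f_0]=0$, because $\mathfrak l_{\pm4}=0$. So $\mathfrak s_0$ commutes with $(\bar e,\bar h,\bar f)$, and by homogeneity with each $\bar{\mathfrak s}_w$. It follows that
$$[h_1,\bar e_1]=[h,\bar e_1]=\bar e_1,\qquad [h_1,\bar f_1]=-\bar f_1,\qquad [e_1,\bar e_1]=[f_1,\bar f_1]=0.$$
These relations and their conjugates are the Chevalley relations of type $A_2$ for the triples $(e_1,h_1,f_1)$ and $(\bar f_1,-\bar h_1,\bar e_1)$. The Serre relations follow from finite dimensionality. ∎

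### 2.4. Consequences

**Corollary 2.4.** *Put $c'=2d_0+d_1$. If $A^{p,q;\ell}\ne0$, then $|p-q|\le c'$ and $\ell+|p-q|\le 2d+c'$.*

*Proof.* By Hodge symmetry we may assume $p\ge q$. Take a joint eigenvector in $A^{p,q;\ell}$ of $h_0,\bar h_0,h_1,\bar h_1,h_2$, with eigenvalues $x_0,y_0,x_1,y_1,x_2$. The coroot $h_1-\bar h_1$ of $\mathfrak{sl}_3$ is conjugate to $h_1$, so $|x_1-y_1|\le d_1$. Hence
$$p-q=(x_0-y_0)+(x_1-y_1)\le c'.$$
For $w=1,2$, apply $f_w^{x_w}$ if $x_w\ge0$ and $e_w^{-x_w}$ otherwise. This gives a nonzero vector and lowers $p+q-\ell$ by $x_1+2x_2$. So $p+q-\ell\ge x_1+2x_2$ by (2.1). Since $p=d+x_0+x_1+x_2$, we get
$$\ell+p-q=2p-(p+q-\ell)\le 2d+2x_0+x_1\le 2d+c'.\qquad ∎$$

**Proposition 2.5.** *Suppose that $\delta_2$ is injective on the weight 4 part $V$ of $A^2$. Then a general $\alpha\in V$ has $r=d_2$ and admits a grading as in Theorem 1.2. If $d_2=d$, then $A_{(j)}$ is the part of $A$ of weight $2j$.*

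*Proof.* Let $\mathfrak t\subset\mathfrak G$ be the Lie subalgebra spanned by the rational elements of types $(j,j;j)$. It contains $\mathfrak s_2$, and $\mathfrak t_2=V$. Let $G$ be the algebraic group of trigraded ring automorphisms of $A_{\mathbb C}$ normalizing $\mathfrak t_{\mathbb C}$. Its Lie algebra contains the derivations in $\mathfrak t_0$. Formula (2.2), applied to $\mathfrak s_2$, gives $[\mathfrak t_0,e_2]=V$. So $Ge_2$ is Zariski open in $V_{\mathbb C}$.

Let $\alpha\in V\cap Ge_2$, so that $r=d_2$. The linear equation $[[\alpha,f],\alpha]=2\alpha$ has a solution $f\in\mathfrak t_{-2}\otimes\mathbb C$, and therefore a rational one. By (L3) there is a homogeneous triple $(\alpha,h_\alpha,f_\alpha)$ in $\mathfrak t$. As in Theorem 2.3(3), $h_\alpha+r$ is a derivation. It is rational of type $(0,0;0)$, and its eigenspaces are the required $A_{(j)}$.

If $d_2=d$, then $h_2=h$ is fixed by $G$, so $h_\alpha=h$ by (L4). Also $A$ is Hodge–Tate by Corollary 2.4. This gives the last claim. ∎

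## 3. Log symplectic pairs

### 3.1. Logarithmic forms

By Theorem A.1 we may assume, without changing $U$ or $c$, that $(X,Y)$ is $\mathbb Q$-factorial, dlt, and locally a finite quotient of an snc pair. We work in these orbifold charts. Put $\mathscr T=\mathscr T_X(-\log Y)$. Let $m=n-c$, which is the largest number of components of $Y$ through a point.

Deligne's theory holds for such pairs [St, §1] and gives the following.

* **(H1)** There is a ring isomorphism $\mathrm{Gr}_FH^*(U;\mathbb C)=\bigoplus_{a,p} H^a(X,\bigwedge^p\mathscr T^*)$. Global logarithmic forms are closed and inject into cohomology.
* **(H2)** The weights of $H^\ell(U)$ are at most $\ell+m$. A global logarithmic $\ell$-form lies in $W_{\ell+j}$ exactly when it is locally a sum of terms with at most $j$ logarithmic factors.

The ring $A=\mathrm{Gr}^WH^*(U;\mathbb Q)$ is polarizable and satisfies (2.1). Deligne's splitting is multiplicative, so it identifies the rings $A_{\mathbb C}$, $H^*(U;\mathbb C)$ and $\mathrm{Gr}_FH^*(U;\mathbb C)$.

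**Proposition 3.1.** *$A$ is a symplectic Hodge ring of order two.*

*Proof.* Let $\pi\in H^0(X,\bigwedge^2\mathscr T)$ be inverse to $\sigma$. By symplectic linear algebra, with the appropriate sign convention, $[\sigma\wedge,\iota_\pi]=p-d$ on $\bigwedge^p\mathscr T^*$. The contraction $\iota_\pi$ commutes with $\bar\partial$ and has order $\le2$ on the Dolbeault algebra of $\bigwedge\mathscr T^*$. Pass to cohomology and use (H1). ∎

### 3.2. Splitting the logarithmic tangent bundle

Apply Theorem 2.3. By (H1), $e_w$ is the class of a logarithmic 2-form $\sigma_w$ with $\sigma_w^{d_w+1}=0$. From now on let $\sigma=\sigma_0+\sigma_1+\sigma_2$. By Theorem 2.3(2), $\sigma^d$ is a nonzero section of the trivial bundle $\mathscr O_X(K_X+Y)$. So $\sigma$ is nondegenerate everywhere. As $\sum d_w=d$, each $\sigma_w$ has constant rank $2d_w$, and
$$\mathscr T=\mathscr T_0\oplus\mathscr T_1\oplus\mathscr T_2,$$
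where $\sigma_w$ is nondegenerate on $\mathscr T_w$ and kills the other summands. Any sum of the $\mathscr T_w$ is the kernel of a closed form, and so is involutive.

Let $\pi_w\in H^0(X,\bigwedge^2\mathscr T_w)$ be inverse to $\sigma_w$. For nonzero scalars $t_w$, both $\sum t_w^{-1}f_w$ and $\sum t_w^{-1}\iota_{\pi_w}$ complete $(\sum t_w\sigma_w,h)$ to a triple. Hence
$$f_w=\iota_{\pi_w}.\tag{3.1}$$

The class $\sigma^d$ is a multiple of $\sigma_0^{d_0}\sigma_1^{d_1}\sigma_2^{d_2}$, so it has type $(n,d_1+2d_2;n)$. By (H2), a generator of $\mathscr O_X(K_X+Y)$ has weight exactly $n+m$. Thus
$$m=d_1+2d_2,\qquad c=2d_0+d_1.\tag{3.2}$$
This proves Theorem 1.4 except for the equality $d_2=r$. Together with (2.1), (H2) and Corollary 2.4, it proves that the inequalities of Theorem 1.5 are necessary.

### 3.3. The curious hard Lefschetz theorem

It remains to check the hypothesis of Proposition 2.5. The device of contracting a bivector with a power of a Kähler form is taken from [DPPT, Lemma 2.1].

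**Lemma 3.2.** *Let $\beta\in H^0(X,\bigwedge^2\mathscr T)$, and suppose that $\iota_\beta\sigma^d\notin W_{n+m-3}$. Then $\iota_\beta\rho\ne0$ for some holomorphic 2-form $\rho$ on $X$.*

*Proof.* By (H2), the $(n-2)$-form $\iota_\beta\sigma^d$ has nonzero residue along some stratum $Z$ of dimension $c$. Viewed as an ordinary bivector, $\beta$ is tangent to $Z$. The residue is $\pm\iota_\beta\Omega_Z$, where $\Omega_Z=\operatorname{Res}_Z\sigma^d$.

Let $\omega$ be an orbifold Kähler form on $X$. Then $\kappa=\iota_\beta(\omega^2)$ is a $\bar\partial$-closed $(0,2)$-form, and on $Z$ we have
$$\kappa\wedge\Omega_Z=\pm\,\omega^2\wedge\iota_\beta\Omega_Z.$$
The right side is nonzero in $H^{c,2}(Z)$, by hard Lefschetz on $Z$. So $[\kappa]\neq0$ in $H^{0,2}(X)$.

Let $\rho$ be the holomorphic form with $[\bar\rho]=[\kappa]$. Then $\int_X\rho\wedge\kappa\wedge\omega^{n-2}\ne0$. At each point, the integrand is a $U(n)$-invariant bilinear pairing of $\rho$ with $\beta$. It is therefore a constant multiple of $(\iota_\beta\rho)\,\omega^n$. ∎

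*Proof of Theorem 1.2.* Suppose that $0\ne\tau\in A^{2,2;2}$ and $\delta_2\tau=0$. We may assume that $\delta_0\tau=i\tau$ and $\delta_1\tau=(2-i)\tau$ with $0\le i\le 2$. As an operator, $\tau$ is a highest weight vector of weight $(i,2-i,0)$ for the three triples. So $\tau\in\mathfrak r_{\mathbb C}$ by Theorem 2.3(1), and
$$(\operatorname{ad}f_0)^i(\operatorname{ad}f_1)^{2-i}\tau$$
is a nonzero element of $\mathfrak r_{\mathbb C}$ of type $(-2,i;-2)$. By (3.1), it is contraction with a nonzero logarithmic bivector $\beta$.

The nonzero class $\iota_\beta\sigma^d$ has weight $n-2+m+i$, so Lemma 3.2 supplies a form $\rho$. The operator $[\iota_\beta,\rho]$ multiplies the unit by the nonzero constant $\iota_\beta\rho$. But it is nilpotent by (L1), a contradiction.

Thus Proposition 2.5 applies and $r=d_2$. The bounds on $r$ follow from (3.2). This also completes the proof of Theorem 1.4. ∎

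*Proof of Corollary 1.3.* If $c=0$, then $U$ has the curious hard Lefschetz property by Theorem 1.2 and Corollary 2.4. That property includes being Hodge–Tate, which forces every log symplectic form into $I^{2,2}$. In pure weight 2 the top power of the form has type $(n,n;n)$, so $m=n$ and $c=0$. ∎

## 4. Examples

**Example 4.1 (Sharpness in Theorem 1.5).** Blow up two general points on one toric boundary component of $\mathbb P^1\times\mathbb P^1$. Let $S$ be the complement of the strict transform of the boundary. It is the union of a torus and two affine lines. The Gysin sequence shows that $H^*(S)$ has one class of each of the types $(0,0;0)$, $(1,1;1)$, $(2,2;2)$ and $(1,1;2)$. In the coordinates
$$(a,b,e)=(\ell-p,\ \ell-q,\ p+q-\ell)$$
these are $(0,0,0)$, $(0,0,1)$, $(0,0,2)$ and $(1,1,0)$.

Write $m=n-c=2k+\epsilon$ with $\epsilon\in\{0,1\}$, and let $E$ be an elliptic curve. Then $U=S^k\times(\mathbb C^*)^\epsilon\times E^c$ is the interior of a product of snc log symplectic surfaces, of coregularity $c$. The inequalities of Theorem 1.5 read
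$$a,b\ge0,\qquad 0\le e\le m,\qquad |a-b|\le c,\qquad 2\max(a,b)+e\le 2c+m.$$
Given a solution, put $s=\max(0,a-c,b-c)$. Then $a-s$ and $b-s$ lie in $[0,c]$, and $2s+e\le m$. Take the class $(1,1,0)$ on $s$ of the copies of $S$, a class $(a-s,b-s,0)$ on $E^c$, and a class $(0,0,e)$ on the remaining factors. Their product has the required type. This completes the proof of Theorem 1.5.

**Example 4.2 (The class $\alpha$ must be general).** Let $U=S\times\mathbb C^*\times E$, so that $r=1$. Let $x$ and $y$ generate $H^1(S)$ and $H^1(\mathbb C^*)$, and put $\alpha=xy\neq0$. A grading as in Theorem 1.2 would have $\ker\alpha=A_{(1)}\oplus A_{(2)}$ and $\operatorname{im}\alpha=A_{(2)}$. So the product of two classes killed by $\alpha$ would be divisible by $\alpha$. This fails for $y$ and the symplectic class of $S$.

**Example 4.3 (A pair which is neither pure nor a product).** Let $(S_1,D_1)$ be obtained by blowing up $\mathbb P^2$ at a point of a smooth cubic. Let $(S_2,D_2)$ be obtained by blowing up $\mathbb P^2$ at a general point on each of two sides of a triangle. The $D_i$ are the strict transforms, and both interiors are simply connected. Choose general points $x_i\in D_i$. Blowing up $x_i$ gives a pair whose interior $U_i$ contains an additional affine line $L_i$.

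On $S_1\times S_2$, blow up the codimension two stratum through $(x_1,x_2)$. This separates the strict transforms of $x_1\times S_2$ and $S_1\times x_2$. Blowing these up gives an snc log symplectic pair [Ha, §4.3] with simply connected interior
$$U=(U_1\times U_2)\setminus(L_1\times L_2).$$
Its logarithmic 2-forms are spanned by the degenerate forms $\sigma_1$ and $\sigma_2$ coming from the factors, so it has no log symplectic form of pure weight. The leaves of $\mathscr T_1$ include both $U_1$ and $U_1\setminus L_1$, which have different Euler characteristics. So $U$ is not a product of interiors of log symplectic surfaces.

## 5. The geometry of the weight decomposition

### 5.1. Residues

We keep the notation of Section 3.2. We may assume $Y\ne\emptyset$, since otherwise $d_0=d$. Fix a stratum $Z$ of dimension $c$, locally given by $z_1=\dots=z_m=0$. The kernel of $\mathscr T|_Z\to\mathscr T_Z$ is $N\otimes\mathscr O_Z$, where $N=\mathbb Q^m$ is spanned by the $z_i\partial_{z_i}$.

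**Lemma 5.1.** *Along $Z$, the bundle $N\otimes\mathscr O_Z$ is a coisotropic subbundle of $\mathscr T_1\oplus\mathscr T_2$. Moreover $\mathscr T_2|_Z=N_2\otimes\mathscr O_Z$ for a rational subspace $N_2\subset N$.*

*Proof.* We use (H2) repeatedly. The form $\sigma_0$ is holomorphic, so it kills $N$. The form $\sigma_0^{d_0}\sigma_1^{d_1}$ is a volume form on $\mathscr T/\mathscr T_2$ with at most $d_1$ logarithmic factors. So the image of $N\otimes\mathscr O_Z$ in $\mathscr T/\mathscr T_2$ has rank at most $d_1=m-2d_2$ at each point. Hence $N\otimes\mathscr O_Z$ is the sum of $\mathscr T_2|_Z$ and a subbundle of $\mathscr T_1|_Z$ of rank $d_1$. That subbundle is Lagrangian, since $\sigma_1$ has at most one logarithmic factor. As $Z$ is compact, the projector onto $\mathscr T_2|_Z$ is constant, with image $N_2\subset N_{\mathbb C}$.

Taking residues along the divisors $z_i=0$ and restricting to $Z$ gives a rational pairing
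$$N\otimes\mathrm{Gr}^W_3H^2(U;\mathbb Q)\longrightarrow H^1(Z;\mathbb Q)(-1).$$
On classes of types $(2,1)$ and $(1,2)$ it is, under (H1), restriction to $Z$ followed by contraction. Let $K$ be the kernel of $\delta_2$ on $\mathrm{Gr}^W_3H^2(U;\mathbb Q)$, a rational Hodge substructure. By (3.1), $\delta_2$ counts the factors from $\mathscr T_2^*$, so $N_2$ annihilates $K$. Conversely, a vector annihilating $\sigma_1\in K_{\mathbb C}$ lies in $N_2$. So $N_2$ is the annihilator of $K$, and is rational. ∎

Let $X'\to X$ be the blow-up of $Z$, performed in the charts. Let $Y'$ and $D$ be the reduced preimages of $Y$ and $Z$. The logarithmic tangent bundle of $(X',Y')$ is the pullback of $\mathscr T$, and we use the same letter for it.

Fix a polarization on $X'$. Since $(X',Y')$ is log canonical and $K_{X'}+Y'\sim0$, the sheaf $\mathscr T$ is semistable of slope zero [CP, Theorem 1.3]. So are its summands and their tensor products. In slope arguments we ignore subsets of codimension two, such as the singular locus.

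### 5.2. The foliation of weight 2

The next proof combines reduction modulo primes with the counting method of Bost [Bo] and Bogomolov–McQuillan [BM]. Druel [Dr] used reduction modulo primes for a similar purpose.

**Proposition 5.2.** *The general leaf of $\mathscr T_2$ is algebraic.*

*Proof.* Let $s=2d_2>0$. Take a general complete intersection curve $C\subset X'$ of high degree, so that $\mathscr T_2|_C$ is semistable [HL, Chapter 7]. Its image under $\gamma:C\to X$ lies in the smooth locus. Choose $o\in C\cap D$ and put $z=\gamma(o)\in Z$.

After renumbering, $\mathscr T_2$ has a frame $\xi_1,\dots,\xi_s$ near $z$ with $\xi_i(z_j)=\delta_{ij}z_j$ for $j\le s$. The $\xi_i$ commute, since their brackets lie in $\mathscr T_2$ and kill $z_1,\dots,z_s$. By Lemma 5.1,
$$\xi_i\equiv\sum_{j=1}^m a_{ij}z_j\partial_{z_j}\pmod{I_Z\mathscr T},\qquad a_{ij}\in\mathbb Q.\tag{5.1}$$

*Step 1: reduction modulo $p$.* Spread everything out over a finitely generated ring and take a general closed fibre, of characteristic $p$. By openness of semistability [HL, §2.3], $\mathscr T^{\otimes i}$ remains semistable for $i\le s$. The rule $\xi\mapsto\xi^p$ defines a linear map
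$$\psi:\mathrm{Fr}^*\mathscr T_2\longrightarrow\mathscr T/\mathscr T_2.$$
Since $I_Z\mathscr T$ is a restricted Lie ideal, (5.1) shows that $\psi$ vanishes along $Z$. On $X'$ its transpose therefore gives a map $(\mathscr T/\mathscr T_2)^*(D)\to\mathrm{Fr}^*\mathscr T_2^*$.

Suppose that this map is nonzero, with saturated image $\mathscr A_0$. Let $\mathscr A_{i+1}$ be the saturation of $\mathscr A_i+\nabla_{\mathscr T}\mathscr A_i$, where $\nabla$ is the canonical connection, and put $\mathscr A_{-1}=0$. The chain stabilizes at some $i<s$. Each quotient $\mathscr A_i/\mathscr A_{i-1}$ receives a generically surjective map from $\mathscr T^{\otimes i}\otimes(\mathscr T/\mathscr T_2)^*(D)$, which is semistable of positive slope.

So the last term of the chain is horizontal and has positive degree. By Cartier descent it comes from a subsheaf of $\mathscr T_2^*$ of positive degree, which is impossible. Hence $\psi=0$. Now $\xi_i^p-\xi_i$ lies in $\mathscr T_2$ and kills $z_1,\dots,z_s$, so $\xi_i^p=\xi_i$.

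*Step 2: linearization.* By Step 1, the nilpotent part of $\xi_i$ on each $\mathscr O_{X,z}/\mathfrak m^k$ vanishes on all general closed fibres. So it is zero. By (5.1), the eigenvalues on $\mathfrak m/\mathfrak m^2$ are rational. Rescale the $\xi_i$ so that these eigenvalues are integers, of absolute value at most $M$. Every element of $\widehat{\mathscr O}_{X,z}$ is then a formal sum of joint eigenvectors of weights $\chi\in\mathbb Z^s$. An eigenvector of weight $\chi$ vanishes at $z$ to order at least $|\chi|_\infty/M$.

*Step 3: counting sections.* Let $\Gamma\subset C\times X$ be the graph of $\gamma$. Let $V$ be the Zariski closure of the germ swept out by the leaves of $\mathscr T_2$ through $\Gamma\cap(C\times U)$. Let $L$ be ample on $C\times X$, and let $g\in H^0(L^k)$ be nonzero on $V$. Let $j$ be the least order of a derivative of $g$ along $\mathscr T_2$ which is nonzero on $\Gamma$. The derivatives of order $j$ define a nonzero section $g^{(j)}$ of
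$$L^k|_\Gamma\otimes\operatorname{Sym}^j\gamma^*\mathscr T_2^*.$$
This bundle is semistable of slope $kb$, where $b=\deg L|_\Gamma$.

Let $t$ be a coordinate at $o$. Trivialize $L$, decompose $g$ into eigenvectors $g_\chi$, and write $g_\chi|_\Gamma=\sum_\nu g_{\chi,\nu}t^\nu$. By Step 2, $g_{\chi,\nu}=0$ for $|\chi|_\infty>M\nu$. For a polynomial $P$ we have
$$P(\xi)g|_\Gamma=\sum_\nu t^\nu\sum_\chi P(\chi)\,g_{\chi,\nu},$$
and this vanishes if $\deg P<j$. Polynomials of degree $\le2sM\nu$ interpolate every function on the lattice points with $|\chi|_\infty\le M\nu$. Hence $g_{\chi,\nu}=0$ whenever $2sM\nu<j$. So $g^{(j)}$ vanishes at $o$ to order at least $j/(2sM)$, and semistability gives $j\le 2sMkb$.

A semistable bundle of rank $\varrho$ and slope $\mu\ge0$ on a curve has at most $\varrho(\mu+1)$ independent sections. Filtering by $j$, we obtain
$$\dim H^0(L^k)|_V\le\sum_{j\le 2sMkb}\binom{j+s-1}{s-1}(kb+1)=O(k^{s+1}).$$
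So $\dim V=s+1$, and the leaves through general points of $C$ are algebraic. Such curves pass through a general point of $X$. ∎

### 5.3. Families of leaves

**Proposition 5.3.** *Let $\sigma=\sigma'+\sigma''$ be a sum of logarithmic forms whose ranks are constant and add up to $n$. Put $\mathscr F=\ker\sigma''$ and $\mathscr G=\ker\sigma'$. Suppose that the general leaf $U'$ of $\mathscr F$ is algebraic.*

1. *The general leaves of $\mathscr F$ are isomorphic, and $U'$ is the interior of a log symplectic pair with form $\sigma'$.*
2. *If $U$ is simply connected, then the general leaf $U''$ of $\mathscr G$ is algebraic, and $U'$ and $U''$ are simply connected. Moreover $U$ is open in $U'\times U''$, with complement of codimension at least two.*

*Proof.* (1) Let $\phi:\mathscr X\to B$ be the normalized family of closures of general leaves, over a small smooth Zariski open base. Let $\nu:\mathscr X\to X$ be the evaluation map. Since $Y$ is $\mathbb Q$-Cartier, $\mathscr Y=\nu^{-1}(Y)$ is a divisor, which we may assume horizontal. Algebraic leaves of a regular foliation are smooth, closed and disjoint. So $\nu$ identifies $\mathscr X\setminus\mathscr Y$ with an open union of leaves $U^\circ\subset U$.

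Let $(X_b,Y_b)$ be a general fibre, of dimension $s$, and let $P$ be a component of $Y_b$. As $\nu$ is finite on $X_b$, there are local functions $g_2,\dots,g_s$ on $X$ which are algebraically independent on $P$. If $t$ is a local equation of a multiple of $Y$, then $d\log t\wedge dg_2\wedge\dots\wedge dg_s$ has a pole along $P$. On $X_b$ this form is a regular multiple of $\sigma'^{\,s/2}$, which generates $\bigwedge^s\mathscr F^*$. So $\sigma'^{\,s/2}$ has a pole along $P$.

Being logarithmic, $\sigma'^{\,s/2}$ has at most a simple pole along every divisor over $X_b$. Hence $(X_b,Y_b)$ is log canonical and log symplectic.

The form $\sigma''$ is pulled back from a symplectic form on $B$. So $\sigma$ is a nondegenerate logarithmic form at the generic points of $\mathscr Y$. By normality, the Hamiltonian vector fields of functions from $B$ extend to vector fields on $\mathscr X$ tangent to $\mathscr Y$. They span $\mathscr G$ and lift the Hamiltonian vector fields on $B$. Since $\phi$ is proper, their flows make $(\mathscr X,\mathscr Y)\to B$ a flat fibre bundle.

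(2) Parallel transport to the fibre $U'$ gives a multivalued submersion $U^\circ\to U'$ with kernel $\mathscr G$. Any point of $U$ has a neighbourhood $\Delta'\times\Delta''$, a product of polydiscs tangent to $\mathscr F$ and $\mathscr G$. It meets $U^\circ$ in the product of $\Delta'$ with a connected dense open subset of $\Delta''$. There each branch depends only on the first coordinate, so it extends to $\Delta'\times\Delta''$.

As $U$ is simply connected, we obtain a holomorphic retraction $g':U\to U'$ with kernel $\mathscr G$, and a holomorphic trivialization of $\phi$. In particular $U'$ is simply connected. So $(X_b,Y_b)$ has no logarithmic 1-forms, and by means of $\sigma'$ no logarithmic vector fields.

The scheme of isomorphisms from $(X_b,Y_b)$ to the fibres of $\phi$ thus has discrete fibres over $B$. The image of our holomorphic section is therefore one of its irreducible components. So $g'$ is algebraic, and the leaves of $\mathscr G$ are algebraic.

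Exchanging $\mathscr F$ and $\mathscr G$ gives a retraction $g'':U\to U''$. The map $(g',g'')$ is étale and birational, hence an open immersion. Its image contains $U'\times\{y\}$ and $\{x\}\times U''$ for general $x$ and $y$. So its complement has codimension at least two. ∎

### 5.4. The foliation of positive weight

**Proposition 5.4.** *If $U$ is simply connected, the general leaf of $\mathscr T_1\oplus\mathscr T_2$ is algebraic.*

*Proof.* Let $\phi:X'\dashrightarrow R$ be the maximal rationally connected fibration, with $R$ smooth and projective. It is almost holomorphic because $X'$ is klt [HM], and $K_R$ is pseudoeffective [GHS, BDPP]. By semistability, $\mathscr Q=\phi^*\Omega_R^1\subset\mathscr T^*$ has degree zero and is saturated in codimension one. The holomorphic form $\sigma_0$ comes from $R$. So $\mathscr Q=\mathscr T_0^*\oplus\mathscr Q'$, where $\mathscr Q'\subset\mathscr T_1^*\oplus\mathscr T_2^*$ has degree zero. It suffices to show that $\mathscr Q'=0$.

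The divisor $D$ dominates $R$. Otherwise some local coordinate $t$ on $R$ would vanish on $D$, and so would $dt=t\,d\log t\in\mathscr T^*$, contradicting saturation. As $R$ is not uniruled, $\phi$ contracts the general fibres of $D\to Z$. So $\mathscr Q$ kills $N$ along $D$.

Put $\pi'=\pi_1+\pi_2$. By Lemma 5.1, the map $\pi':\bigwedge^2\mathscr Q\to\mathscr O$ vanishes along $D$, and hence everywhere by semistability. Thus for $g\in\mathbb K=\mathbb C(R)$, the vector field $\pi'(dg)$ is tangent to the generic fibre. It lies in the Lie algebra of the connected automorphism group of the generic fibre and its boundary.

This group is linear, since the fibre is rationally connected. It contains no $\mathbb G_a$, since a variety covered by affine lines has no logarithmic volume form. So it is a torus. Split it over a finite Galois extension $\mathbb K'/\mathbb K$, and let $\mathfrak a$ be its complexified cocharacter lattice. Let $\widehat X$ be the normalization of $X'$ in $\mathbb C(X)\otimes_{\mathbb K}\mathbb K'$. The rule $dg\mapsto\pi'(dg)\in\mathfrak a\otimes\mathbb K'$ gives a Galois equivariant rational map
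$$\mathscr Q|_{\widehat X}\dashrightarrow\mathfrak a\otimes\mathscr O_{\widehat X},$$
which is injective on $\mathscr Q'$.

We claim that this map is regular along every prime divisor $P\subset\widehat X$. Let $g$ be regular at the generic point of the image of $P$ in $R$, and put $\xi=\pi'(dg)$. We must show that $\lambda=\xi(u)/u\in\mathbb K'$ is regular along $P$, for each rational eigenfunction $u$ of the torus. This is clear if $P$ dominates $R$. If not, some $u^kv$ with $k>0$ and $v\in\mathbb K'$ is a unit along $P$. The derivation $\xi$ kills $\mathbb K'$ and is regular on $X'$ at the image of $P$. Derivations lift to normalizations [Se], so $\xi$ is regular along $P$. Hence so is $k\lambda=\xi(u^kv)/(u^kv)$.

A degree zero subsheaf of a trivial bundle is constant in codimension one. So, outside codimension two, $\mathscr Q'|_{\widehat X}=\mathfrak a'\otimes\mathscr O$ for a subspace $\mathfrak a'\subset\mathfrak a$. Inertia groups act trivially on the fibres of a pulled back bundle, hence on $\mathfrak a'$. The Galois representation $\mathfrak a'$ is therefore unramified over $U$ in codimension one. As $U$ is simply connected, it is trivial. So $\mathfrak a'$ descends to a space of logarithmic 1-forms, which is zero because $H^1(U)=0$. ∎

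*Proof of Theorem 1.6.* Restriction to a leaf preserves $I^{2,w}$. So (1) follows from Propositions 5.2 and 5.3(1). For (2), Propositions 5.4 and 5.3(2) embed $U$ in $U_0\times U'$, where $U'$ is simply connected and has log symplectic form $\sigma_1+\sigma_2$. On an orbifold model of $U'$, the two summands have constant rank, since $\sigma_w^{d_w+1}=0$. The general leaf of $\ker\sigma_1$ on $U'$ is algebraic by Proposition 5.2. Apply Proposition 5.3(2) once more. ∎

## Appendix A. Orbifold models

We use the extension theorem [GKKP, Theorem 1.5]: a reflexive logarithmic form on a log canonical pair extends to a log resolution, with logarithmic poles only over the non-klt locus. In particular, the form $\sigma$ of Definition 1.1 is logarithmic on an snc compactification of $U$, and so is closed.

**Theorem A.1.** *Every log symplectic pair has a crepant $\mathbb Q$-factorial dlt model with the same interior. Locally, such a model is the quotient of an snc pair by a finite group acting freely in codimension one.*

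*Proof.* The first step is known; compare [Sv]. Take a $\mathbb Q$-factorial dlt modification $(X_1,Y_1)$ [Ko, §1.4]. It is an isomorphism over $U$. Run a $K_{X_1}$-minimal model program over $X$ [BCHM]. On the result $(X_2,Y_2)$, the divisor $-Y_2\sim K_{X_2}$ is nef over $X$. By the negativity lemma [KM, Lemma 3.39], $Y_2$ is the full preimage of $Y$. Since $Y_2$ is $\mathbb Q$-Cartier, this remains true on a $\mathbb Q$-factorial dlt modification of $(X_2,Y_2)$. Rename that model $(X,Y)$.

Let $Y_1,\dots,Y_k$ be the components through a given point. Taking roots of local equations of their multiples gives a local Galois cover $V$, étale over the smooth locus, on which $Y_i$ becomes a reduced Cartier divisor $V_i=\{t_i=0\}$. Let $x\in V$ lie over the given point. The pair $(V,\sum V_i)$ is dlt [KM, Proposition 5.20], and $V$ is smooth off its boundary.

Near $x$, each $V_i$ is normal and klt, and each $V_i\cap V_j$ is irreducible [Ko, §4.2]. Since $V_i$ is normal and Cartier, the pair is snc at every codimension one point of $V_i$. We must show that it is snc at $x$.

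As $\sigma$ is closed, its double residues are constants $c_{ij}$. Subtract $\sum_{i<j} c_{ij}\,d\log t_i\wedge d\log t_j$ from $\sigma$. The residue of the difference along $V_i$ is a closed reflexive 1-form, which extends to a resolution $\mu$ of $V_i$. Since $V_i$ has rational singularities, the exponential sequence gives $R^1\mu_*\mathbb C=0$. So near $x$ the residue is $dw_i$ for a holomorphic function $w_i$, which we extend to $V$. Thus
$$\sigma=\sum_{i<j}c_{ij}\,d\log t_i\wedge d\log t_j+\sum_i d\log t_i\wedge dw_i+\omega,$$
where $\omega$ is a reflexive form without poles.

The form $t_1\cdots t_k\,\sigma^d$ generates $\mathscr O_V(K_V)$. Expanding it modulo $(t_1,\dots,t_k)$ shows that $\mathscr O_V(K_V)$ is generated at $x$ by
$$\Omega=dt_1\wedge\dots\wedge dt_k\wedge\eta$$
for some reflexive form $\eta$. Define $\xi_i(g)$ by replacing $dt_i$ with $dg$ in this expression and dividing by $\Omega$. By normality the $\xi_i$ are holomorphic vector fields near $x$, and $\xi_i(t_j)=\delta_{ij}$.

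The flow of $\sum\xi_i$ carries $x$ off the boundary, and hence to a smooth point. So $V$ is smooth at $x$, and the $t_i$ are part of a coordinate system. ∎
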